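\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title{Monochromatic arm exponents for a large number of arms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behavior for large $j$ of the monochromatic $j$-arm exponent $\alpha_j'$ of critical site percolation on the triangular lattice. This exponent is known to lie strictly between the polychromatic exponents $\alpha_j=(j^2-1)/12$ and $\alpha_{j+1}$, and simulations have suggested that $\alpha_j'-\alpha_j$ stays close to $1/10$ or grows slowly. We prove that this difference tends to $0$, and that it is equal to $(\sqrt3/2)^j$ up to a polynomial factor.

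The proof uses a form of color switching that applies to arms of a single color in an annulus, the commutation relations for several $\SLE_6$ strands, and the description by Liouville quantum gravity of the times at which these strands touch each other.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A motivation from color switching}

Color the hexagons of the honeycomb lattice black or white, independently and with probability $1/2$. Consider the event that the annulus formed by the hexagons with centers in $\{n<|z|\le N\}$ is crossed by $j$ disjoint paths of prescribed colors. If both colors occur, one can start from an interface, discover the arms one after the other, and switch colors along the way \cite{ADA}. This shows that the exponent does not depend on the colors. Smirnov and Werner \cite{SW} proved that it is
\[ \alpha_j=\frac{j^2-1}{12}. \]

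When all the arms are black, there is no interface to start from and the argument breaks down. Let $\pi_j(n,N)$ be the probability that there are $j$ disjoint black crossings. Beffara and Nolin \cite{BN} proved that for each $j\ge2$ there is an exponent $\alpha_j'$ such that $\pi_j(n,N)=N^{-\alpha_j'+o(1)}$ as $N\to\infty$, for every fixed large $n$, and that
\begin{equation}\label{BN}
\alpha_j<\alpha_j'<\alpha_{j+1}.
\end{equation}
The value $\alpha_1'=5/48$ was obtained in \cite{LSW}, and the backbone exponent $\alpha_2'=0.3566\ldots$ was computed by Nolin, Qian, Sun and Zhuang \cite{NQSZ}. For $j\ge3$, we are not aware of any improvement on \eqref{BN}. The interval in \eqref{BN} has length about $j/6$, so that even the linear term in the expansion of $\alpha_j'$ has remained open.

\subsection{Content of the paper}

Throughout, we write
\[ \lambda=\sqrt3/2, \]
and $c$, $C$ denote positive constants that do not depend on $j$ and may change from line to line.

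\begin{theorem}\label{main}
For all $j\ge2$,
\[ c\,j^{-3/2}\lambda^j\ \le\ \alpha_j'-\frac{j^2-1}{12}\ \le\ C\,j^4\lambda^j. \]
In particular, $\alpha_j'-\alpha_j\to0$ and $(\alpha_j'-\alpha_j)^{1/j}\to\sqrt3/2$ as $j\to\infty$.
\end{theorem}

The theorem does not give a closed formula for any single $\alpha_j'$, and the two polynomial factors are not expected to be optimal.

Here is the mechanism. Suppose that $j$ interfaces $\eta_1,\ldots,\eta_j$ cross the annulus. One can recolor the hexagons along them so as to create $j$ disjoint black arms, and this costs nothing. However, a configuration with $j$ black arms may be obtained from many systems of interfaces, which wind differently. We show that this overcounting disappears if one forbids \emph{cycles}. A cycle is a loop around the annulus that follows $\eta_1$ forward in time up to a point where it touches $\eta_2$, then follows $\eta_2$ forward up to a point where it touches $\eta_3$, and so on until it closes. The gap $\alpha_j'-\alpha_j$ is therefore governed by the rate at which cycles appear along $j$ interfaces that are conditioned to be long.

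A cycle has to return to its starting time after $j$ steps, each of which tends to push it forward. In a suitable parametrization, this is a large deviation event for a random walk with explicit steps, and $\lambda$ is the minimum of the Laplace transform of one step.

\subsection{Relation to earlier work}

\begin{itemize}
\item The strategy bears some resemblance to the computation by Miller and Werner \cite{MW} of the hook-up probability for conformal loop ensembles. There, commutation relations describe a system of strands up to one unknown. This unknown is evaluated in a very long rectangle, through a first moment computation for the Poisson process of excursions between contact times, and it is compared with an exact symmetry of the lattice model. Our proof has three loosely analogous steps. Our unknown is the rate of the places where $j$ strands can be rewired around the annulus, and the contacts of one strand with the boundary are replaced by contacts between neighboring strands.

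\item Jacobsen and Zinn-Justin \cite{JZ} estimated $\alpha_j'$ numerically for $j\le6$, and fitted their values with an expression for which $\alpha_j'-\alpha_j$ grows linearly. Beffara and Nolin observed that the data were compatible with $\alpha_j'=\alpha_j+5/48$. The value $j=2$ of this last formula was disproved in \cite{NQSZ}. Theorem~\ref{main} shows that neither formula describes the large $j$ behavior.

\item The observation that black arms can be rerouted so as to change their winding is at the heart of \cite{BN}. Liouville quantum gravity (LQG) was used for $j=2$ in \cite{NQSZ}, together with Liouville conformal field theory. We only need the welding theorems of Duplantier, Miller and Sheffield \cite{DMS}. The martingale of Section~\ref{Scomm} and its relation to Dyson's Brownian motion go back to Cardy \cite{Cardy} and Dub\'edat \cite{Dub}; see also Healey and Lawler \cite{HL}.
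\end{itemize}

A first moment heuristic, which we do not prove, suggests that the correct prefactor in Theorem~\ref{main} is a multiple of $\sqrt j$. The function $\sqrt j\,\lambda^j$ varies by less than $10\%$ for $2\le j\le6$, which would explain the plateau seen in the simulations.

\subsection{Structure of the paper}

In Section~\ref{Sdisc}, we define cycles and prove the color switching lemma. In Section~\ref{Scomm}, we describe $j$ interfaces that are conditioned to be long. In Section~\ref{Smain}, we reduce Theorem~\ref{main} to two lemmas about cycles. Section~\ref{Slqg} describes the contact times, and the two lemmas are proved in Sections~\ref{Sproof1} and~\ref{Sproof2}. The appendix contains the computation that produces $\lambda$.

By \eqref{BN}, it is enough to prove the theorem for large $j$. We assume from now on that $j\ge5$.

\section{Interfaces and their cycles}\label{Sdisc}

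\subsection{On the lattice}

Fix $R>1$ and distinct points $x=(x_1,\ldots,x_j)$ in clockwise order on the unit circle. Take the lattice with small mesh $1/n$, and call \emph{free} the hexagons with centers in $\{1<|z|\le R\}$. The hexagons that border this annulus from the inside form a ring. We cut the ring into arcs $A_1,\ldots,A_j$, where $A_i$ runs from $x_i$ to $x_{i+1}$.

We lift the ring and the annulus to their universal cover, which is a strip. The arcs are then indexed by $i\in\Z$ from left to right. All families indexed by $\Z$ are understood to be periodic: the deck transformation increases the index by $j$.

A \emph{system} is a family $\eta=(\eta_i)$ of disjoint crosscuts of the strip along the edges of the lattice. The path $\eta_i$ starts with the edge between $A_{i-1}$ and $A_i$, and it ends when it first reaches the outer boundary. We parametrize it by its edges, so that it has a left hexagon and a right hexagon at each time. Let $W_i$ be the set of its left hexagons, $B_i$ the set of its right hexagons, and $\Lambda_i$ the set of all hexagons that lie to the left of $\eta_i$. Since the paths are disjoint,
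\begin{equation}\label{sector}
B_i\cup W_{i+1}\subset\Lambda_{i+1}\setminus\Lambda_i.
\end{equation}

A \emph{contact} between $\eta_i$ and $\eta_{i+1}$ is a pair of times $(t,s)$ such that the right hexagon of $\eta_i$ at time $t$ is free and is also the left hexagon of $\eta_{i+1}$ at time $s$. A \emph{cycle} is a periodic sequence $(t_i,s_{i+1})$ of contacts between $\eta_i$ and $\eta_{i+1}$ such that
\[ s_i\le t_i\quad\text{for all } i. \]
It is \emph{strict} if, for all $i$, we have $s_i<t_i$ and $t_i$ is the first time at which $\eta_i$ runs along the corresponding hexagon.

We compare two models. In the \emph{ordinary model}, the free hexagons of the annulus are colored by fair coins. We let $\mathcal M$ be the event that there are $j$ disjoint black paths of free hexagons that join $A_1,\ldots,A_j$ respectively to the outer boundary.

In the \emph{alternating model}, we color the free hexagons of one fundamental domain by fair coins. We extend the coloring to the strip so that the deck transformation preserves colors if $j$ is even and exchanges them if $j$ is odd. The arc $A_i$ is black for even $i$ and white for odd $i$. An interface starts from each $x_i$, and we let $\mathcal X$ be the event that all of them reach the outer boundary. On $\mathcal X$, they form a system.

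\begin{lemma}\label{switch}
With the right-hand sides referring to the alternating model,
\[ \pi_j(n,Rn)\ge\P[\mathcal X,\ \text{no cycle}]\qquad\text{and}\qquad \P[\mathcal M]\le\P[\mathcal X,\ \text{no strict cycle}]. \]
\end{lemma}

\begin{proof}
For a system $\eta$, let $G(\eta)$ be the event, in the ordinary model, that for all $i$ the free hexagons of $B_i$ are black and those of $W_{i+1}\setminus B_i$ are white. By \eqref{sector}, this prescribes exactly one color for each free hexagon adjacent to $\eta$. So does the event that the interfaces of the alternating model are equal to $\eta$. These two events therefore have the same probability. On $G(\eta)$, the sets $B_1,\ldots,B_j$ contain $j$ disjoint black crossings. It is thus enough to prove the two following claims.

\smallskip
\emph{Claim 1: The events $G(\eta)$, for systems $\eta$ with no cycle, are disjoint.}

Suppose that $G(\eta)$ and $G(\tilde\eta)$ both hold and that $\eta$ has no cycle. Let $s_i$ be the first time at which the left hexagon of $\eta_i$ is not in $\tilde\Lambda_i$, with $s_i=\infty$ if there is no such time.

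Suppose that $s_i<\infty$, and let $h$ be this hexagon. It is free, because the ring hexagons of $W_i$ are in $A_{i-1}\subset\tilde\Lambda_i$. It is adjacent to the previous left hexagon, which is in $\tilde\Lambda_i$. Hence $h\in\tilde B_i$, and $h$ is black. Since $G(\eta)$ holds, $h$ must be the right hexagon of $\eta_{i-1}$ at some time $t_{i-1}$, so that $(t_{i-1},s_i)$ is a contact.

Let $h'$ be the left hexagon of $\eta_{i-1}$ at time $t_{i-1}$. If $h'$ were in $\tilde\Lambda_{i-1}$, then its neighbor $h$ would be in $\tilde\Lambda_{i-1}\cup\tilde B_{i-1}\subset\tilde\Lambda_i$, which is not the case. Hence $s_{i-1}\le t_{i-1}<\infty$. Repeating this $j$ times produces a cycle.

All the $s_i$ are therefore infinite. This means that $W_i\subset\tilde\Lambda_i$, and so $\Lambda_i\subset\tilde\Lambda_i$ for all $i$. If $\tilde\eta$ has no cycle either, then $\eta=\tilde\eta$ by symmetry.

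\smallskip
\emph{Claim 2: On $\mathcal M$, the event $G(\eta)$ holds for some system $\eta$ with no strict cycle.}

Call a system \emph{black} if all free hexagons of the sets $B_i$ are black. Suppose that we are given disjoint connected sets of hexagons $D_i\supset A_i$ that reach the outer boundary, and whose other hexagons are free and black. Their left boundaries then form a black system. In particular, black systems exist on $\mathcal M$.

There are finitely many systems. Among the black ones, keep those for which the sum over one period of the positions of the endpoints, measured from left to right, is minimal. Among these, choose one for which the sets $\Lambda_i$ are minimal for inclusion, and call it $\eta$.

If a free hexagon $h\in W_i\setminus B_{i-1}$ were black, we could reroute $\eta_i$ around the left side of $h$ without meeting $\eta_{i-1}$. This would contradict minimality, so $G(\eta)$ holds.

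Suppose that $\eta$ has a strict cycle, and let $h_i$ be the hexagon of the contact $(t_i,s_{i+1})$. Let $B_i^-$ consist of $A_i$ and of the right hexagons of $\eta_i$ up to time $s_i$. Let $B_i^+$ consist of its right hexagons from time $t_i$ onwards. These two sets are disjoint. Indeed, $h_i\notin B_i^-$ by strictness, and any other common hexagon would, together with a part of $\eta_i$ (and of $A_i$), separate $h_i$ from $\eta_{i+1}$.

The right hexagon of $\eta_{i+1}$ at time $s_{i+1}$ is adjacent to $h_i$. The sets $D_{i+1}=B_{i+1}^-\cup B_i^+$ are therefore connected and disjoint, and their left boundaries form a black system. Since $B_i^+\subset\Lambda_{i+1}$, the path of index $i+1$ in this system ends strictly to the left of $\eta_{i+1}$. This contradicts the choice of $\eta$.
\end{proof}

\subsection{In the scaling limit}\label{limit}

The interfaces of the alternating model can be explored in any order, each one up to a stopping time. The \emph{hull} $K$ is the complement of the unbounded component of what remains. We say that the exploration is \emph{alive} as long as no tip has been disconnected from infinity.

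In a live exploration, the boundary arc between two consecutive tips has a single color, and each new hexagon is a fair coin. So the parity of $j$ plays no role, and the known results on percolation interfaces apply \cite{Smi,SW,CN1,CN2}. We use them in the following form.

\begin{itemize}
\item[(P1)] As $n\to\infty$, the explored curves converge jointly in law for the uniform distance modulo reparametrization. In the limit, given a live exploration, any one of the curves continues as a radial $\SLE_6$ aimed at infinity in the complement of $K$, until it disconnects another tip. At that moment, two interfaces have joined each other.
\item[(P2)] In the limit, no point is visited three times by the union of the curves, and every point where two curves meet is a limit of lattice contacts. These are the usual consequences of the fact that the six-arm exponent is larger than $2$ and that the half-plane three-arm exponent is larger than $1$.
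\end{itemize}

We denote the limiting law by $\P_x$. For continuous curves, a contact is a pair $(t,s)$ with $\eta_i(t)=\eta_{i+1}(s)$, the indices being taken modulo $j$. Cycles and strict cycles are defined by the inequalities $s_i\le t_i$ and $s_i<t_i$ respectively.

By compactness, lattice cycles converge along subsequences to cycles. By (P2), a strict cycle of the limiting curves gives rise to a strict lattice cycle, with a probability that tends to $1$.

\section{Consequences of the commutation relations}\label{Scomm}

Set
\[ Z(x)=\prod_{k<l}|x_k-x_l|^{1/3},\qquad\text{so that}\qquad e^{\alpha_j}Z\le e^{j^2}. \]
For a live exploration, map the complement of $K$ conformally onto the exterior of the unit disk, fixing infinity with positive derivative. Let $y$ be the images of the tips, and define
\[ M=\operatorname{cap}(K)^{\alpha_j}Z(y), \]
where $\operatorname{cap}$ is the logarithmic capacity. We set $M=0$ when the exploration is no longer alive. Note that $M$ tends to $0$ when a tip gets disconnected.

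Write $y_k=e^{i\theta_k}$, and let $\eta_1$ grow so that $\log\operatorname{cap}(K)$ increases at unit speed. Then $\theta_1$ is a Brownian motion of speed $6$, and $d\theta_k=\cot((\theta_k-\theta_1)/2)\,dt$ for $k\ne1$. The identity $\cot(a-b)(\cot b-\cot a)=1+\cot a\cot b$ gives
\[ 3\,\partial_1^2Z+\sum_{k\ne1}\cot\frac{\theta_k-\theta_1}{2}\,\partial_kZ=-\alpha_jZ. \]
So $M$ is a martingale, whichever curve is being explored, and it is bounded as long as the hull is bounded. Since $M$ does not depend on the order of exploration, there is a law $\Q_x$ on $j$ infinite curves such that
\begin{equation}\label{tilt}
\Q_x[E]=\E_x[M\,\one_E]/Z(x)
\end{equation}
for every bounded exploration and every event $E$ that it determines. Under $\Q_x$, the exploration stays alive, and its continuation has law $\Q_y$ after mapping out the hull. By Girsanov's theorem, each curve continues as a radial $\SLE_6(2,\ldots,2)$, with force points at the other tips.

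We will also grow the $j$ curves simultaneously, each of them contributing at unit rate to $\log\operatorname{cap}(K)$. Under $\Q_x$, the tips then follow the circular Dyson Brownian motion
\[ d\theta_k=\sqrt6\,d\beta_k+2\sum_{l\ne k}\cot\frac{\theta_k-\theta_l}{2}\,dt, \]
where the $\beta_k$ are independent Brownian motions. This is the usual computation \cite{Cardy,HL} as long as the mapped curves stay in disjoint neighborhoods of their starting points, and one iterates it using the Markov property.

The tips never collide, and their invariant law $\nu$ has a density proportional to $Z^4$. For independent uniform points, $\log Z$ has mean $0$, so that $Z^4$ has mean at least $1$. It follows that
\begin{equation}\label{nu}
\nu[Z<1/2]\le1/16,\qquad \nu[Z^{-2}]\le1 .
\end{equation}

Running the stationary Dyson motion for all real times defines $j$ curves from $0$ to $\infty$. We call their law $\Q$, and we write $K_r$ for the hull of capacity $r$ in the simultaneous growth. The law $\Q$ is scale invariant, and $K_r\subset B(0,4r)$. Given the past up to $K_r$, the mapped future has law $\Q_y$, where $y$ has law $\nu$.

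\begin{lemma}\label{seq}
Under $\Q$, the curve $\eta_1$ is a whole-plane $\SLE_6(2j-2)$. For $2\le k\le j$, given $\eta_1,\ldots,\eta_{k-1}$, the curve $\eta_k$ is a chordal $\SLE_6(0;2(j-k))$ from $0$ to $\infty$ in the domain that lies between the right boundary of $\eta_{k-1}$ and the left boundary of $\eta_1$.
\end{lemma}

\begin{proof}
Given $K_r$, the curve $\eta_1$ continues as a radial $\SLE_6(2,\ldots,2)$. The angles $\Theta_2<\cdots<\Theta_j$ in $(0,2\pi)$ between its force points and its driving point satisfy
\[ d\Theta_k=\cot(\Theta_k/2)\,dt+\sum_{l\ge2}\cot(\Theta_l/2)\,dt+\sqrt6\,d\beta. \]
The derivative of $\theta\mapsto\cot(\theta/2)$ is at most $-1/2$, so $\Theta_j-\Theta_2\le2\pi e^{-t/2}$. By comparison, the solution of $d\Theta=j\cot(\Theta/2)\,dt+\sqrt6\,d\beta$ started from $\Theta_2$ stays between $\Theta_2$ and $\Theta_j$. This is the equation for $\SLE_6(2j-2)$, and its solution converges to equilibrium. Letting $r\to0$, we find that the driving function of $\eta_1$ is that of the whole-plane $\SLE_6(2j-2)$.

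Now condition on $K_r$ and on $\eta_1,\ldots,\eta_{k-1}$ up to a large radius. The curve $\eta_k$ continues as a radial $\SLE_6(2,\ldots,2)$. As this radius tends to infinity, the target and the first $k-1$ tips converge to the same prime end at infinity. By the usual change from radial to chordal coordinates, the conditional law becomes that of a chordal $\SLE_6$ with force points of weight $2$ at the tips of $\eta_{k+1},\ldots,\eta_j$. As $r\to0$, these force points converge from the right to the starting point. The claim follows from the continuity of the driving function in the positions of the force points \cite[Section~2.2]{IG1}.
\end{proof}

\section{Main steps of the proof of Theorem~\ref{main}}\label{Smain}

The next two lemmas say that under $\Q$, the logarithmic distance between cycles is about $\lambda^{-j}$. They are proved in Sections~\ref{Sproof1} and~\ref{Sproof2}.

\begin{lemma}\label{few}
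Let $R=\exp(c\,j^{-1}\lambda^{-j})$, with $c$ small enough. For all large $j$, there exists $x$ with $Z(x)\ge1/2$ such that, with $\Q_x$-probability at least $1/2$, the curves stopped when they reach radius $R$ have no cycle.
\end{lemma}

\begin{lemma}\label{many}
Let $N_R$ be the event that the parts of the curves traced between $K_1$ and $K_R$ contain no strict cycle. For all large $j$, there exists $C_j$ such that for all $R\ge1$,
\[ \Q[N_R]\le C_j\,R^{-c\,j^{-3/2}\lambda^j}. \]
\end{lemma}

We will also use a standard way of gluing black arms. Suppose that two overlapping annuli are each crossed by $j$ disjoint black paths, and that their overlap contains $j$ disjoint black circuits. Removing fewer than $j$ hexagons leaves one of the paths in each annulus and one of the circuits intact. By Menger's theorem, the union of the annuli is therefore crossed by $j$ disjoint black paths. The same holds for a chain of annuli. It also holds for paths that start from the arcs $A_i$, if one treats each arc as one vertex. By the Russo--Seymour--Welsh (RSW) estimates, an annulus with ratio of radii $2^j$ contains $j$ disjoint black circuits with probability at least $c^j$.

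\subsection{The upper bound}

Take $R$ and $x$ as in Lemma~\ref{few}. When all the curves are stopped at radius $R$, we have $M\le e^{j^2}R^{\alpha_j}$. By \eqref{tilt}, the $\P_x$-probability that this exploration is alive and has no cycle is at least $\frac14e^{-j^2}R^{-\alpha_j}$. Lemma~\ref{switch} and Section~\ref{limit} then show that for all large $n$,
\[ \pi_j(n,Rn)\ge e^{-2j^2}R^{-\alpha_j}. \]

Let $S=2^{-j}R$. We glue the annuli with radii $S^kn$ and $RS^kn$ for $0\le k<m$. By Harris' inequality,
\[ \pi_j(n,S^mn)\ge\bigl(c^je^{-2j^2}R^{-\alpha_j}\bigr)^m. \]
Letting $m\to\infty$ gives $\alpha_j'\log S\le\alpha_j\log R+Cj^2$. Therefore,
\[ \alpha_j'-\alpha_j\le\frac{\alpha_j\,j\log2+Cj^2}{\log R-j\log2}\le Cj^4\lambda^j. \]

\subsection{The lower bound}

Here $j$ is fixed and $R$ tends to infinity. We apply Lemma~\ref{switch} to the annulus with outer radius $5R$.

Crossings of disjoint annuli are independent, so $\limsup_n\pi_j(n,5Rn)\ge(5R)^{-\alpha_j'}$. By RSW, the arcs $A_i$ are joined to radius $2^j$ by disjoint black paths with a probability that is bounded below independently of $n$. Gluing gives
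\[ \limsup_{n\to\infty}\P[\mathcal M]\ge c_j(x)R^{-\alpha_j'}, \]
where $c_j(x)>0$ is locally bounded below and does not depend on $R$.

A hull of capacity $R$ stays within radius $4R$. By Lemma~\ref{switch} and Section~\ref{limit}, the left-hand side is therefore at most the $\P_x$-probability that the simultaneous growth is alive up to capacity $R$ and has created no strict cycle. By \eqref{tilt},
\[ c_j(x)R^{-\alpha_j'}\le Z(x)\,R^{-\alpha_j}\,\Q_x\bigl[Z(y)^{-1}\one_{\{\text{no strict cycle}\}}\bigr], \]
where $y$ denotes the tips at capacity $R$.

We divide by $Z(x)$ and integrate with respect to $\nu$. Then $y$ has law $\nu$ as well. By (P2), the mapped curves have the same contacts as the corresponding parts of the whole-plane curves. The Cauchy--Schwarz inequality and \eqref{nu} give
\[ c_j\,R^{-\alpha_j'}\le R^{-\alpha_j}\,\Q[N_R]^{1/2} \]
for some $c_j>0$. Lemma~\ref{many} now yields $\alpha_j'-\alpha_j\ge c\,j^{-3/2}\lambda^j$. \qed

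\section{The contact times}\label{Slqg}

\subsection{Background}

We work with $\sqrt{8/3}$-LQG. We use the following results of \cite{DMS} (see Section~1.4 there, and in particular Theorems~1.15--1.17), in which the curves are independent of the surfaces.

\begin{itemize}
\item[(L1)] A whole-plane $\SLE_6(3w/2-2)$ cuts a quantum cone of weight $w$ into two independent quantum wedges. The region between the two outer boundaries of the curve has weight $2/3$, and the rest has weight $w-2/3$.
\item[(L2)] Let $w_k=2(1+\rho_k)/3$ with $\rho_1,\rho_2\ge0$. An $\SLE_6(\rho_1;\rho_2)$ cuts a wedge of weight $w_1+2/3+w_2$ into three independent wedges of weights $w_1$, $2/3$ and $w_2$. The middle one is the region between the two outer boundaries of the curve.
\item[(L3)] In both cases, the curve cuts the wedge that it fills into two independent forested lines, whose law does not depend on the weights. Parametrize the curve by quantum natural time. Then the times at which it visits the points at quantum length $\ell$ on its left and right boundaries are two independent $2/3$-stable subordinators in $\ell$, with the same law.
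\item[(L4)] A wedge of weight $2/3$ is a Poisson chain of two-pointed quantum disks. Their left and right boundary lengths have an intensity proportional to $(\ell+\ell')^{-5/2}d\ell\,d\ell'$ (see also \cite[Section~7]{AHS}).
\end{itemize}

We sample the curves from $\Q$, and an independent cone of weight $4j/3$ in its circle average embedding. In the unit disk, the area measure of this cone is
\begin{equation}\label{area}
\mu(dz)=|z|^{2(j-5)/3}\mu^0(dz),
\end{equation}
where $\mu^0$ is the LQG measure of a whole-plane Gaussian free field with zero average on the unit circle. We recall that $\E[\mu^0(B(0,\eps))]\le C\eps^2$. Also, any given ball of radius $\eps$ in the unit disk has $\mu^0$-mass at least $\eps^C$, except with probability $C\eps^c$.

From now on, the curves are parametrized by quantum natural time.

\subsection{Independent subordinators}

\begin{lemma}\label{sub}
For each $i$, the set of contacts between $\eta_i$ and $\eta_{i+1}$ is the closed range of a two-dimensional subordinator $(U_i,V_i)$ with Laplace exponent
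\[ \Phi(p,q)=\frac{p-q}{p^{2/3}-q^{2/3}}. \]
These $j$ subordinators are independent.
\end{lemma}

\begin{proof}
By Lemma~\ref{seq}, we can apply (L1) to $\eta_1$. We then apply (L2) to $\eta_2,\ldots,\eta_j$ in turn, the curve $\eta_k$ being drawn in a wedge of weight $2+4(j-k)/3$. This cuts the cone into $2j$ independent wedges of weight $2/3$. Of these, $j$ are filled by the curves, and the other $j$ are the gaps between consecutive curves.

The points where $\eta_i$ meets $\eta_{i+1}$ are the cut points of the gap between them. By (L4), their quantum distances to the origin along the two sides of the gap form the closed range of a subordinator. Its Laplace exponent is a multiple of
\[ \iint\bigl(1-e^{-a\ell-b\ell'}\bigr)(\ell+\ell')^{-5/2}\,d\ell\,d\ell'=\mathrm{const}\cdot\frac{a^{3/2}-b^{3/2}}{a-b}. \]

By (P2), such a point is visited only once by each of the two curves. Its two visiting times are thus obtained by applying to these lengths the subordinators of (L3) for the right side of $\eta_i$ and for the left side of $\eta_{i+1}$. This amounts to substituting $a=p^{2/3}$ and $b=q^{2/3}$, up to a linear change of the parameter. Different values of $i$ involve different gaps and different forested lines, which gives the independence.
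\end{proof}

For $t>0$, let $f_i(t)$ be the value of $V_i$ when $U_i$ first exceeds $t$. We show in the appendix that $\log(f_i(t)/t)$ has density
\begin{equation}\label{step}
\lambda\,e^{\xi/6}\,\frac{1}{2\pi\cosh(\xi/2)}.
\end{equation}
Note that the last factor is a symmetric probability density with exponential tails.

\subsection{Natural time and radius}

Let $\tau_i(r)$ be the natural time reached by $\eta_i$ in the hull $K_r$. Crude estimates will be enough, because the windows that we consider are exponentially long in $j$.

\begin{lemma}\label{clock}
For $0<\eps\le r\le1/4$:
\begin{itemize}
\item[(a)] the probability that $\eta_i[0,\eps^{1/2}]\subset B(0,\eps)$ for some $i$ is at most $Cj\eps^c$;
\item[(b)] the probability that $\tau_i(r)\le\eps^{Cj}$ for some $i$ is at most $e^{Cj^2}(\eps/r)^c$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal A_i(t)$ be the total area of the disks of the two forested lines of $\eta_i$ that have been completely surrounded by time $t$. By (L3) and scaling, it has the law of $t^{4/3}\mathcal A$, where the law of $\mathcal A$ does not depend on $j$.

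Both $\mathcal A$ and $1/\mathcal A$ have polynomial tails. Indeed, $\mathcal A$ is at most the value at time $1$ of a $3/4$-stable subordinator. In the other direction, the duration and the area of the trees attached to the first $\ell$ units of a forested line are stable subordinators in $\ell$.

(a) On the event in question, $\mathcal A_i(\eps^{1/2})\le\mu(B(0,\eps))$. Except with probability $C\eps^c$, the left-hand side is larger than $\eps$, and the right-hand side is smaller than $\eps$ by \eqref{area} and Markov's inequality.

(b) Let $\delta=\eps/r$, which we may assume to be small. We map out $K_{r/e}$, we call $x$ the tips, and we look at the growth up to $K_r$. Each curve contributes $1/j$ to the logarithm of the capacity. Its own log-capacity in the mapped picture is at least as large, since the presence of the other curves can only decrease its contributions.

A radial $\SLE_6$ run for time $1/j$ surrounds a ball of radius $\delta$ at distance at least $\delta$ from the unit circle, except with probability $C(j\delta)^c$. This is because it has a conditional chance bounded below to do so at each dyadic scale between $C\delta$ and $1/j$. By \eqref{tilt}, the density of $\Q_x$ with respect to $\P_x$ for this stage is at most $e^{j^2}/Z(x)$, and $\nu[1/Z]\le1$ by \eqref{nu}. So all the mapped curves surround such a ball, except with probability $e^{Cj^2}\delta^c$.

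By Koebe's theorem, $\eta_i[0,\tau_i(r)]$ then surrounds a ball of radius $c\eps^2$ that lies in the unit disk, at distance at least $c\eps^2$ from the origin. This ball can be chosen independently of the field. By \eqref{area}, its area is at least $\eps^{Cj}$, except with probability $C\eps^c$. So $\mathcal A_i(\tau_i(r))\ge\eps^{Cj}$, and the upper tail of $\mathcal A$ gives the claim, with a larger value of $C$.
\end{proof}

\section{Proof of Lemma~\ref{few}}\label{Sproof1}

Fix $t>0$, and suppose that the whole-plane curves have a cycle with $s_1\in[t,et]$. Then $t_1\ge t$. Almost surely, $t$ is not in the closed range of $U_1$, so Lemma~\ref{sub} gives $s_2\ge f_1(t)$. Hence $t_2\ge f_1(t)$. Since $f_1(t)$ is independent of $(U_2,V_2)$, we get $s_3\ge f_2(f_1(t))$ in the same way. After $j$ steps,
\[ f_j\circ\cdots\circ f_1(t)\le s_1\le et. \]

By independence, the logarithm of $f_j\circ\cdots\circ f_1(t)/t$ is a sum $S_j$ of $j$ independent variables with density \eqref{step}. Therefore,
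\begin{equation}\label{first}
\Q\bigl[\text{there is a cycle with } s_1\in[t,et]\bigr]\le\P[S_j\le1]\le e^{1/6}\,\E\bigl[e^{-S_j/6}\bigr]=e^{1/6}\lambda^j.
\end{equation}

Now let $R=e^L$ with $L=c_0\,j^{-1}\lambda^{-j}$, and let $r=R^{-2}$. Map out $K_r$, call $x$ the tips, and stop the mapped curves at radius $R$. By Koebe's theorem, the corresponding parts of the whole-plane curves lie in $B(0,4rR)=B(0,4/R)$.

We apply Lemma~\ref{clock}(a) with $\eps=4/R$ and Lemma~\ref{clock}(b) with $\eps=R^{-3}$. They show that the corresponding natural times of $\eta_1$ all lie in $[e^{-CjL},1]$, except with probability $e^{Cj^2-cL}$. This probability tends to $0$ as $j\to\infty$.

The interval $[e^{-CjL},1]$ is covered by at most $CjL+1$ intervals of the form $[t,et]$. By \eqref{first}, the probability that the stopped curves have a cycle is at most
\[ CjL\lambda^j+o(1)=Cc_0+o(1). \]
This is smaller than $1/4$ if $c_0$ is small and $j$ is large. Given $x$, the mapped curves have law $\Q_x$. So the set of $x$ for which the $\Q_x$-probability of a cycle exceeds $1/2$ has $\nu$-measure at most $1/2$. Together with \eqref{nu}, this proves the lemma. \qed

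\section{Proof of Lemma~\ref{many}}\label{Sproof2}

We first prove the corresponding statement in natural time: for large $j$ and all $T,D>0$,
\begin{equation}\label{nat}
\Q\bigl[\text{no strict cycle has all its times in }[T,Te^D]\bigr]\le C\exp\bigl(-c\,j^{-3/2}\lambda^jD\bigr).
\end{equation}

We explore the subordinators in successive attempts. Before an attempt, the $i$-th subordinator has been stopped at some position $(u_i,v_i)$, and we have a number $m\ge T$ that is at least as large as all these coordinates. Initially, the positions are $(0,0)$ and $m=T$.

The attempt goes as follows. Set $z_1=e^{3j}m$. For $i=1,\ldots,j$, give up if $z_i<e^{2j}m$. Otherwise, run the $i$-th subordinator until $U_i$ exceeds $z_i$, and call $(t_i,z_{i+1})$ its new position. This is a contact, and $t_i>z_i$. The attempt \emph{succeeds} if it is completed and $m\le z_{j+1}<z_1$. In that case, we obtain a strict cycle with all its times at least $T$, by taking $s_i=z_i$ for $2\le i\le j$ and $s_1=z_{j+1}$.

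By the strong Markov property,
\[ z_{i+1}=v_i+(z_i-u_i)\,e^{\xi_i}, \]
where the $\xi_i$ have density \eqref{step} and are independent of each other and of the previous attempts. Let $S_k=\xi_1+\cdots+\xi_k$, and consider the event
\[ E=\bigl\{S_j\in[-2,-1]\text{ and }|S_k|\le j/2\text{ for all }k\le j\bigr\}. \]
On $E$, an induction gives $|\log(z_{k+1}/z_1)-S_k|\le Cke^{-2j}$ for all $k\le j$, because $u_i,v_i\le m$. So the attempt succeeds on $E$ when $j$ is large.

Let $\tilde\P$ be the law under which the steps have density $1/(2\pi\cosh(\xi/2))$. By the local central limit theorem, $\tilde\P[S_j\in[-2,-1]]\ge c/\sqrt j$. On the other hand, $\tilde\P[\max_k|S_k|>j/2]\le Ce^{-cj}$. Hence
\[ \P[E]=\lambda^j\,\tilde\E\bigl[e^{S_j/6}\one_E\bigr]\ge c\,j^{-1/2}\lambda^j. \]

After the attempt, we replace $m$ by the maximum $m'$ of $z_1$ and of all the coordinates reached so far. Then
\[ \log(m'/m)\le3j+\sum_i\zeta_i,\qquad \zeta_i=\log\bigl(\max(t_i,z_{i+1})/z_i\bigr), \]
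where the sum is over the steps that were carried out. The overshoot of the stable subordinator $U_i$ has a polynomial tail, and so does $e^{\xi_i}$. So $\E[e^{c\zeta_i}]\le C$, conditionally on the past. By Chernoff's bound, after $k$ attempts we have $m\le Te^{Cjk}$, except with probability $e^{-k}$.

Take $k=\lfloor D/(Cj)\rfloor$. The probability in \eqref{nat} is at most $(1-c\,j^{-1/2}\lambda^j)^k+e^{-k}$, which proves \eqref{nat}.

We now return to the Euclidean scale. By scale invariance, we may consider the parts of the curves traced between $K_{1/(4R)}$ and $K_{1/4}$, and we may assume that $R$ is large. We apply Lemma~\ref{clock}(a) with $\eps=1/R$, and Lemma~\ref{clock}(b) with $r=1/4$ and $\eps=R^{-1/(4Cj)}$. Except with probability $e^{Cj^2}R^{-c/j}$, they give
\[ \tau_i(1/(4R))\le R^{-1/2}\quad\text{and}\quad\tau_i(1/4)\ge R^{-1/4}\qquad\text{for all }i. \]
In that case, $N_R$ implies that no strict cycle has all its times in $[R^{-1/2},R^{-1/4}]$. By \eqref{nat},
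\[ \Q[N_R]\le e^{Cj^2}R^{-c/j}+C\,R^{-c\,j^{-3/2}\lambda^j}. \]
For large $j$, the second exponent is the smaller one in absolute value. This proves the lemma, and completes the proof of Theorem~\ref{main}. \qed

\appendix
\section{The law of one step}

We derive \eqref{step}. Let $(U,V)$ be a subordinator with Laplace exponent $\Phi$, and let $f(t)$ be the value of $V$ when $U$ first exceeds $t$. Since $\Phi$ is homogeneous, $f(t)$ has the law of $tf(1)$.

Let $\mathbf e$ and $\mathbf e'$ be independent standard exponential variables, and let $p=b^3>0$. The first of the two events ``$U$ exceeds $\mathbf e$'' and ``$V$ exceeds $\mathbf e'/p$'' occurs at rate $\Phi(1,p)=(1+b+b^2)/(1+b)$. The second event occurs at rate $\Phi(0,p)=b$. The probability that the first event occurs strictly before the second is therefore
\[ \E\bigl[e^{-p\,\mathbf e f(1)}\bigr]=1-\frac{\Phi(0,p)}{\Phi(1,p)}=\frac1{1+b+b^2}. \]

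We multiply by $p^{v-1}$, with $0<v<2/3$, and integrate over $p$:
\[ \Gamma(v)\Gamma(1-v)\,\E[f(1)^{-v}]=3\int_0^\infty\frac{b^{3v-1}\,db}{1+b+b^2}=\frac{3\pi\sin(\pi/3-\pi v)}{\sin(\pi/3)\sin(3\pi v)}. \]
Using $\Gamma(v)\Gamma(1-v)=\pi/\sin(\pi v)$ and $\sin3z=4\sin z\,\sin(\pi/3-z)\sin(\pi/3+z)$, we obtain
\[ \E[f(1)^{-v}]=\frac{\sqrt3/2}{\cos(\pi(1/6-v))}. \]
Finally,
\[ \int_{-\infty}^{\infty}\frac{e^{u\xi}\,d\xi}{2\pi\cosh(\xi/2)}=\frac1{\cos(\pi u)}\qquad\text{for }|u|<1/2. \]
Comparing the last two formulas shows that $\log f(1)$ has density \eqref{step}.

\end{document}
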